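\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\sA}{\mathscr A}
\newcommand{\sE}{\mathscr E}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\hub}{hub}
\DeclareMathOperator{\Aut}{Aut}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}

\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}

\title[Tours and localization]{Localization in sparse random graphs from tours on trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Tours on trees, Galton--Watson trees, Erd\H os--R\'enyi graphs, Anderson localization}
\subjclass[2020]{Primary 05C80, 47B80, 60B20}

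\begin{abstract}
The Erd\H os--R\'enyi graph of fixed mean degree $c>1$ converges locally to the Poisson Galton--Watson tree. Physicists have predicted since the 1990s that the tails of its spectrum form a localized phase. We prove this for every $c>1$. Outside a bounded interval, the adjacency operator of the tree almost surely has pure point spectrum, with a basis of exponentially decaying eigenvectors. We also prove that the corresponding eigenvectors of the finite graph, a positive proportion of all its eigenvectors, concentrate on boundedly many vertices. The randomness in this model is discrete. In place of a density we use the numbers of tours of a tree, which act as the digits of its Green function at high energy.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

\subsection{}
Let $T$ be the Galton--Watson tree with root $o$ and Poisson offspring of mean $c>1$. It is the local limit of the Erd\H os--R\'enyi graph $G(N,c/N)$. Almost surely its adjacency operator $A$ is essentially self-adjoint on the finitely supported vectors \cite{bls}. Let $\mu_T$ be the spectral measure of $A$ at $o$. Then $\mu_c=\EE\mu_T$ is the limiting eigenvalue distribution of $G(N,c/N)$ \cite{bl}, and its support is all of $\RR$.

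The physics literature predicts that the states of large enough energy $|E|$ are localized; see for instance Fyodorov--Mirlin \cite{fm} and Biroli--Monasson \cite{bm}. The rigorous results closest to this prediction are the following.
\begin{enumerate}
\item The set $\sA$ of atoms of $\mu_c$ is dense, because of eigenvectors with finite support \cite{ccfst}. Salez \cite{salez1,salez2} showed that $\sA$ is the set of totally real algebraic integers.
\item The measure $\mu_c$ has a continuous part for all $c>1$ \cite{bsv}. For large $c$, Arras--Bordenave \cite{ab} proved that $A$ has an absolutely continuous part when $T$ is infinite.
\item Hiesmayr--McKenzie \cite{hm} proved localization for $N^{o(1)}$ extreme eigenvectors of $G(N,c/N)$. Their eigenvalues tend to infinity with $N$, so they are not seen by $\mu_c$.
\item Alt--Ducatez--Knowles \cite{adk} established a localized phase when the mean degree grows with $N$. It too contains a vanishing proportion of the eigenvalues.
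\item For the Anderson model on a regular tree, localization at extreme energies is classical when the potential has a regular density \cite{am,aw}. Those proofs average over a continuous random variable, and $T$ has none.
\end{enumerate}

\subsection{}
Our purpose is to prove the prediction for every $c>1$. We write $|x|$ for the distance from $x$ to $o$. All norms of vectors are $\ell^2$ norms.

\begin{thm}\label{thm:tree}
For every $c>1$ there are $E_0,\kappa>0$ such that the following hold almost surely.
\begin{enumerate}
\item The spectrum of $A$ in $\{|E|>E_0\}$ is pure point. The corresponding spectral subspace has an orthonormal basis of eigenvectors $A\psi=E\psi$, each of which satisfies
\begin{equation}\label{eq:decay}
\|\psi\one_{|x|>r}\|\le |E|^{-\kappa r}\quad\text{for all large $r$}.
\end{equation}
\item Let $E$ be an eigenvalue with $|E|>E_0$. If $E\in\sA$, its eigenspace is the closed span of finitely supported eigenvectors. If $E\notin\sA$, then $E$ is simple and its eigenvector vanishes nowhere.
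\item If $T$ is infinite, then infinitely many eigenvalues are of the second kind.
\end{enumerate}
\end{thm}

Together with \cite{ab}, this shows that for large $c$ the operator $A$ has both extended states and a localized phase. Our $E_0$ is very large, and we do not locate the transition between the two.

By (ii) and (iii), the number
\[
m_c=\mu_c\bigl(\{|E|>E_0\}\smallsetminus\sA\bigr)
\]
is positive. Call an eigenvalue of a finite graph \emph{$(r,\varepsilon)$-localized} if there is a set $S$ of at most $r$ vertices such that every unit vector $\chi$ in its eigenspace has $\|\chi\one_{S^c}\|\le\varepsilon$.

\begin{thm}\label{thm:graph}
Let $X_N(r,\varepsilon)$ be the number of $(r,\varepsilon)$-localized eigenvalues $\lambda$ of $G(N,c/N)$ with $|\lambda|>E_0$, counted with multiplicity. Then for every $\varepsilon>0$,
\[
\lim_{r\to\infty}\liminf_{N\to\infty}\frac{\EE X_N(r,\varepsilon)}{N}\ge m_c .
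\]
\end{thm}

The rest of the mass of $\mu_c$ in $\{|E|>E_0\}$ lies on $\sA$. It corresponds to eigenvalues whose multiplicity is of order $N$, for which localization depends on the choice of a basis.

\subsection{}
Our method has points in common with Gunnells's enumeration of tours on trees \cite{gunnells}. There a tour is assembled from independent choices at the vertices, and so a weighted count of tours becomes a count of weighted trees, governed by an equation $P=x\Phi(P)$. We keep the tour numbers of an individual tree instead of summing over trees. At large energy these integers are the digits of the Green function, and the $i$th digit is the size of the $i$th generation plus a function of the earlier generations. Since generations grow exponentially, prescribing $\ell$ digits has a probability exponentially small in $\ell^2$. This is enough to overcome the exponential growth of $T$. An equation for weighted trees also gives the lower bound on eigenvectors that we need.

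Several other ingredients have a history. The recursion \eqref{eq:recursion} has been used for localization since \cite{aat}. The exclusion of double resonances is the scheme of multiscale analysis \cite{vdk}, and the elimination of the energy by counting intervals is in the spirit of \cite{bg}. Combining unique continuation with anticoncentration is the approach to discrete disorder of \cite{bk,ds}. Imbrie \cite{imbrie} exploits the hierarchy of influences of more and more distant sites. Lemma \ref{lem:subtrees} is a form of anchored expansion \cite{cp}, and Salez \cite{salez2} related expansion to atoms.

We proceed as follows. In \S\ref{s:tours} we introduce tours and their generating functions, and in \S\ref{s:uc} we prove the lower bound on eigenvectors. The digits are studied in \S\ref{s:digits}. In \S\ref{s:paths} we show that a long path is very unlikely to carry an approximate eigenvector of prescribed energy. Theorem \ref{thm:tree} is proved in \S\ref{s:pp}, and Theorem \ref{thm:graph} in \S\ref{s:graphs}.

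\section{Tours and generating functions}\label{s:tours}

\subsection{}
Let $B_r$ be the subtree $\{|x|\le r\}$, let $A_r$ be its adjacency matrix, and let $Z_r$ be the number of vertices with $|x|=r$. Put $b=2c$. Then $\EE|B_r|\le b^r$. The sum $\sum_x b^{-|x|}$ has finite mean, so almost surely
\begin{equation}\label{eq:growth}
\sum_{x\in T}b^{-|x|}<\infty,\qquad |B_r|\le b^r\quad\text{for all large $r$}.
\end{equation}
Let $\xi$ be the extinction probability. We recall that $c\xi<1$, and that $e^{c(s-1)}<s$ for $\xi<s<1$. A \emph{random tree of depth $r$} is a copy of $B_r$.

\begin{defn}
A \emph{tour} of a rooted tree $\tau$ is a closed walk starting at the root. We write $t_i(\tau)$ for the number of tours of length $2i$. If $\tau$ is finite, we put
\[
g_\tau(z)=\sum_{i\ge0}t_i(\tau)z^{-2i-1},\qquad D_\tau(z)=1/g_\tau(z).
\]
\end{defn}

For example $t_1(T)=Z_1$ and $t_2(T)=Z_1^2+Z_2$. Sorting tours by the subtree they cover gives
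\[
\EE t_i(T)=\sum_{S}\sum_{v\in S}c^{|S|-1}\frac{a_{S,i}(v)}{|\Aut S|},
\]
where $S$ runs over unlabeled trees and $a_{S,i}(v)$ counts the closed walks of length $2i$ from $v$ that cover $S$. The walks that use all edges equally often give the hypergraph Catalan numbers of \cite{gunnells}. For instance, in $\EE t_4=c+14c^2+28c^3+14c^4$ the coefficient of $c^2$ includes $C^{(2)}_2=6$.

The rational function $g_\tau$ is the entry at the root of $(z-A_\tau)^{-1}$, where $A_\tau$ is the adjacency matrix of $\tau$. Let $g_x$ be this function for the tree formed by $x$ and its descendants. A tour from $x$ is a sequence of visits to children, each with its own tour. Hence
\begin{equation}\label{eq:recursion}
g_x=\Bigl(z-\sum_{y\text{ child of }x}g_y\Bigr)^{-1}.
\end{equation}
In particular $\Im D_\tau(z)\ge\Im z$ when $\Im z>0$.

\subsection{}\label{ss:spine}
By a \emph{path} we mean a sequence $o=x_0,x_1,\dots,x_n$ in which each vertex is a child of the one before. Deleting its edges from $B_R$ leaves \emph{side trees} $\tau_0,\dots,\tau_n$, rooted at $x_0,\dots,x_n$. If $\nu$ is Poisson of mean $c$, then $\EE[\nu f(\nu-1)]=c\,\EE f(\nu)$. Applying this $n$ times gives, for $F\ge0$ and $n\le R\le\infty$,
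\begin{equation}\label{eq:spine}
\EE\sum_{\text{paths}}F(\tau_0,\dots,\tau_n)=c^n\,\EE F(\tilde\tau_0,\dots,\tilde\tau_n),
\end{equation}
where the $\tilde\tau_i$ are independent random trees of depths $R-i$. For $R=\infty$ the right side is unchanged when the path is reversed. Therefore an almost sure property of the rooted tree $T$ holds almost surely for every choice of root. We refer to this as \emph{rerooting}.

A \emph{segment} is a list of consecutive vertices of a path. We number them $1,\dots,n$ and call them \emph{sites}. Given a function $u$ on $B_R$, we write $\psi_1,\dots,\psi_n$ for its values on the segment. We write $\psi_0$ and $\psi_{n+1}$ for its values at the previous and the next vertex of the path, with the value $0$ if there is no such vertex.

\begin{lem}\label{lem:side}
Let $E\in\RR$, $0<\eta\le1/4$, $z=E+\mathrm i\eta$, and $D_i=D_{\tau_i}(z)$. Suppose that $\|u\|\le1$, and that the restriction of $(A_R-E)u$ to $\tau_i$ has norm at most $\eta$. Then
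\begin{align}
|D_i\psi_i-\psi_{i-1}-\psi_{i+1}|&\le2\sqrt{\eta|D_i|},\label{eq:side1}\\
|\psi_i|\,|D_i\psi_i-\psi_{i-1}-\psi_{i+1}|&\le4\sqrt\eta.\label{eq:side2}
\end{align}
\end{lem}

\begin{proof}
Let $e$ be the indicator of the root of $\tau_i$. On $\tau_i$ we have $(z-A_{\tau_i})u=(\psi_{i-1}+\psi_{i+1})e+f$ with $\|f\|\le2\eta$. Moreover $\|(z-A_{\tau_i})^{-1}e\|^2=|\Im g_{\tau_i}|/\eta$. Thus
\[
|\psi_i-g_{\tau_i}(\psi_{i-1}+\psi_{i+1})|\le2\sqrt{\eta|g_{\tau_i}|},
\]
which is \eqref{eq:side1}. It follows that $w=|D_i||\psi_i|^2$ satisfies $w\le2+2\sqrt{\eta w}$. Hence $w\le4$, and \eqref{eq:side2} follows.
\end{proof}

\section{Subtrees and unique continuation}\label{s:uc}

\subsection{}
Let $S$ be a finite subtree of $T$ containing $o$. Let $\partial(S)$ be the number of its vertices that have a child outside $S$. A \emph{hub} is a vertex with at least $\Delta$ children in $T$, and $\hub(S)$ is the number of hubs in $S$.

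\begin{lem}\label{lem:subtrees}
There are $\Delta,\delta_0>0$, depending only on $c$, such that almost surely
\begin{equation}\label{eq:expand}
\partial(S)-2\hub(S)\ge\delta_0|S|
\end{equation}
for all but finitely many $S$.
\end{lem}

\begin{proof}
For $\rho>0$ and $0<\beta<1$, put
\[
P_R=\EE\sum_{S\subset B_R}\rho^{|S|}\beta^{\partial(S)-2\hub(S)}.
\]
The weight is a product over the vertices of $S$. Choosing which children of the root belong to $S$, we find $P_R=\rho\,\Phi(P_{R-1})$, where $P_{-1}=0$ and
\[
\Phi(s)=\EE\Bigl[\beta^{-2\cdot\one_{\nu\ge\Delta}}\bigl((1-\beta)s^\nu+\beta(1+s)^\nu\bigr)\Bigr].
\]
Fix $s\in(\xi,1)$, so that $\EE s^\nu<s$. Take $\beta$ small and then $\Delta$ large, so that $\Phi(s)<s$, and put $\rho=s/\Phi(s)>1$. Since $\Phi$ is increasing, $P_R\le s$ for all $R$. Thus almost surely only finitely many $S$ have weight at least $1$. The others satisfy \eqref{eq:expand} with $\delta_0=\log\rho/\log(1/\beta)$.
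\end{proof}

\subsection{}
Let $\psi\colon T\to\RR$ solve $A\psi=E\psi$ pointwise. The \emph{amplitude} of an edge $xy$ is $\max(|\psi(x)|,|\psi(y)|)$. The \emph{clusters} of $\psi$ are the components left after deleting the edges of amplitude $0$. The restriction of $\psi$ to a cluster, extended by zero, is again a solution.

\begin{prop}\label{prop:uc}
There is $C_1\ge1$, depending only on $c$, such that almost surely the following hold for solutions with $|E|\ge\Delta+1$ and $\psi(o)\ne0$.
\begin{enumerate}
\item Only finitely many $E$ admit such a solution in which the cluster of $o$ is finite.
\item Suppose that the cluster of $o$ is infinite, and that $\Lambda\ge2$ satisfies $2|E|\le\Lambda^2$. Then for all large $n$ there is a path with $n$ vertices whose edges all have amplitude at least $\Lambda^{-C_1n}$.
\end{enumerate}
\end{prop}

\begin{proof}
For $0<\varepsilon<|\psi(o)|$, let $S(\varepsilon)$ be the component of $o$ formed by edges of amplitude greater than $\varepsilon$. Put $\varepsilon'=\varepsilon/(2|E|)$. We claim that if $S=S(\varepsilon)$ is finite, then
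\begin{equation}\label{eq:gain}
|S(\varepsilon')\smallsetminus S|\ge\partial(S)-2\hub(S).
\end{equation}
Let $x\in S$ have a child outside $S$. Then $|\psi(x)|\le\varepsilon$. So $x\ne o$, and $|\psi|>\varepsilon$ at the parent of $x$. At most $\hub(S)$ such vertices $x$ are hubs.

Suppose that $x$ also has a child $y\in S$. Then $|\psi(y)|>\varepsilon$, and $y$ is the vertex nearest to $o$ in its component of $\{|\psi|>\varepsilon\}$. This component lies in $S$. A vertex maximizing $|\psi|$ on it has degree at least $|E|$, so it is a hub. Different $x$ give different components, so there are at most $\hub(S)$ vertices $x$ of this type.

For each remaining $x$, the equation at $x$ shows that $|\psi|>\varepsilon/(|E|+\Delta)\ge\varepsilon'$ at $x$ or at one of its children. Hence $x$ has a child in $S(\varepsilon')\smallsetminus S$. This proves \eqref{eq:gain}.

If the cluster of $o$ is finite, it equals both $S(\varepsilon)$ and $S(\varepsilon')$ for small $\varepsilon$. By \eqref{eq:gain} it is one of the exceptional subtrees of Lemma \ref{lem:subtrees}, and $E$ is one of its eigenvalues. This proves (i).

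For (ii) we may assume that all $S(\varepsilon)$ are finite. Their union is infinite, so for some $\varepsilon_0$ they satisfy \eqref{eq:expand} whenever $\varepsilon\le\varepsilon_0$. Then $|S(\varepsilon_0\Lambda^{-2j})|\ge(1+\delta_0)^j$. By \eqref{eq:growth}, for large $n$ this set is not contained in $B_n$ once $(1+\delta_0)^j>b^n$. We can take $C_1=1+2\log b/\log(1+\delta_0)$.
\end{proof}

\section{Tour numbers as digits}\label{s:digits}

\subsection{}\label{ss:constants}
We first fix some constants, all depending only on $c$. Choose $\xi<\xi_1<\xi_2<1/c$. By the Chernoff bound there is $\delta\in(0,1)$ with
\[
\PP\bigl(\mathrm{Bin}(n,1-\xi_1)<\delta n\bigr)\le\xi_2^n\quad\text{for all $n$}.
\]
Choose an integer $d\ge4$ with $c^d\xi_2^{d-1}<1$, and put
\[
\gamma=\frac{\delta}{120},\qquad \alpha=\frac{\gamma}{40C_1},\qquad K=\frac{11d^8\log b}{\alpha}.
\]
After these we choose a large integer $\ell$, then a large integer $Q$, and then a large integer $\Lambda_0$. Each has to exceed finitely many bounds that depend only on the earlier choices. We put
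\[
q=c^{-\ell^2/8},\qquad L=6\ell.
\]
From now on $\Lambda\ge\Lambda_0$ is an integer, and $z$ satisfies
\begin{equation}\label{eq:z}
\Lambda\le|z|\le6\Lambda,\qquad \Im z>0.
\end{equation}

\begin{defn}
A rooted tree is \emph{rich} if its generation sizes satisfy $Z_0Z_1\dotsm Z_{\ell-1}\ge c^{\ell^2/4}$. A finite rooted tree is \emph{calm} at $z$ if its generations $0,\dots,\ell+1$ have at most $Q$ vertices in all, and $|g_y(z)|\le1$ for every $y$ in generation $\ell+1$. A site is rich or calm if its side tree is.
\end{defn}

On survival, $Z_i/c^i$ has a positive limit almost surely. Hence for large $\ell$ a random tree of depth at least $\ell$ is rich with probability at least $1-\xi_1$. Richness does not depend on $z$. By \eqref{eq:spine} and the Borel--Cantelli lemma, almost surely the following holds for all large $n$.
\begin{itemize}
\item[(R)] Every path with $n$ vertices has at least $\delta n$ rich sites. On every path $x_0,\dots,x_{dn+1}$, a proportion at least $\delta$ of the sites $x_{n+1},\dots,x_{dn}$ are rich.
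\end{itemize}
Indeed, the expected numbers of exceptions are at most $(c\xi_2)^n$ and $c(c^d\xi_2^{d-1})^n$.

\begin{prop}\label{prop:digits}
A calm tree satisfies $3\Lambda/4\le|D_\tau(z)|\le9\Lambda$. If $\tau$ is a random tree of finite depth at least $\ell+1$, then for every $w\in\mathbb C$,
\[
\PP\bigl(\text{$\tau$ is rich and calm, and $|D_\tau(z)-w|\le\Lambda^{-2\ell}$}\bigr)\le q.
\]
\end{prop}

\begin{proof}
Let $\tau$ be calm, and let $A'$ be the adjacency matrix of its generations $0,\dots,\ell$. By \eqref{eq:recursion}, $g_\tau(z)$ is the entry at the root of $(z-A'-U)^{-1}$. Here $U$ is diagonal and supported on generation $\ell$, where $U(x)$ is the sum of $g_y(z)$ over the children of $x$. We have $\|A'+U\|\le2Q$, so
\[
g_\tau(z)=\sum_{j\ge0}a_jz^{-j-1},\qquad |a_j|\le(2Q)^j,
\]
where $a_j$ is the entry at the root of $(A'+U)^j$. For large $\Lambda$ this gives the bounds on $|D_\tau|$.

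The matrix $U$ does not contribute to $a_j$ when $j\le2\ell$. In that range the odd coefficients vanish and $a_{2i}=t_i(\tau)$. Suppose that the tour numbers of two calm trees $\tau,\tau'$ first differ at $i\le\ell$. They are integers, so for large $\Lambda$ we have $|g_\tau-g_{\tau'}|\ge|z|^{-2i-1}/2$. Consequently
\[
|D_\tau-D_{\tau'}|\ge\tfrac12(3\Lambda/4)^2(6\Lambda)^{-2\ell-1}>2\Lambda^{-2\ell}.
\]
Thus all calm trees with $|D_\tau-w|\le\Lambda^{-2\ell}$ have the same tour numbers $t_1^*,\dots,t_\ell^*$.

A tour of length $2i$ that reaches generation $i$ goes straight there and straight back. Hence $t_i-Z_i$ is determined by generations $0,\dots,i-1$. Given these generations, $Z_i$ is Poisson of mean $cZ_{i-1}$. A Poisson variable of mean $\lambda$ takes each value with probability at most $\lambda^{-1/2}$. By successive conditioning,
\[
\EE\prod_{i=1}^{\ell}\Bigl(Z_{i-1}^{1/2}\,\one_{t_i=t_i^*}\Bigr)\le1.
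\]
For a rich tree with the prescribed tour numbers the product is at least $1/q$.
\end{proof}

\subsection{}
Hubs far from the root can make $g_\tau(z)$ large, so it is not obvious that most trees are calm. The digits show that such an influence rarely travels far.

\begin{prop}\label{prop:calm}
For each $z$ satisfying \eqref{eq:z}, a random tree of finite depth fails to be calm with probability at most $q$.
\end{prop}

\begin{proof}
Put $k=2d\ell$ and $p=q/(2c^{\ell+1})$. We take $\ell$ so large that
\begin{equation}\label{eq:half}
c^k\bigl(2kq+\xi_1^{k-2\ell}\bigr)\le1/2.
\end{equation}
This is possible because $c^d\xi_1^{d-1}<1$. Take $Q$ with $\PP(|B_{\ell+1}|>Q)\le q/2$. We show by induction on $R$ that a random tree of depth $R$ satisfies
\begin{equation}\label{eq:p}
\PP(|g_o(z)|>1)\le p.
\end{equation}
If this holds for depths less than $R$, then a random tree of depth at most $R$ fails to be calm with probability at most $q/2+c^{\ell+1}p=q$. So \eqref{eq:p} implies the proposition, and we may use this bound in the induction step.

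For large $\Lambda$, outside an event of probability $p/2$ every vertex of $B_{k+\ell+1}$ has at most $\Lambda-1$ children. At such a vertex, $|g|\le1$ holds if it holds at all the children. This settles the case $R\le k+\ell+1$. For larger $R$ it remains to show that, with probability at least $1-p/2$, no path $x_0,\dots,x_k$ has both $|g_{x_0}|>1$ and $|g_{x_k}|>1$.

Suppose that $|g_{x_0}|>1$ and that $\tau_0,\dots,\tau_{k-1}$ are calm. For $0\le i<k$ define
\[
f_{-1}=0,\qquad f_i=(D_i-f_{i-1})^{-1},\qquad w_i=D_i-f_{i-1}-g_{x_{i+1}}.
\]
Then $|f_i|\le2/\Lambda$ and $|w_0|=1/|g_{x_0}|<1$. By \eqref{eq:recursion},
\[
w_{i+1}=1/g_{x_{i+1}}-f_i=w_if_i/g_{x_{i+1}}.
\]
If $|w_i|\le1$, then $|g_{x_{i+1}}|\ge\Lambda/2-1$, so $|w_{i+1}|\le|w_i|/\Lambda$. Hence $|w_j|\le\Lambda^{-2\ell}$ for $2\ell\le j<k$.

Therefore $|g_{x_0}|>1$ implies one of three events:
\begin{itemize}
\item some $\tau_i$ with $i<k$ is not calm;
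\item no $\tau_j$ with $2\ell\le j<k$ is rich;
\item some such $\tau_j$ is rich and calm, and $|w_j|\le\Lambda^{-2\ell}$.
\end{itemize}
Apply \eqref{eq:spine} and condition on $\tau_k$. The quantity $D_j-w_j$ does not depend on $\tau_j$. So by Proposition \ref{prop:digits} the three events have conditional probabilities at most $kq$, $\xi_1^{k-2\ell}$ and $kq$. By induction $\PP(|g_{\tau_k}|>1)\le p$. Now \eqref{eq:half} bounds the expected number of paths in question by $p/2$.
\end{proof}

\section{Resonant segments}\label{s:paths}

\subsection{}
Consider a segment with $n$ sites and finite side trees, and put
\[
m=\lfloor\delta n/(30L)\rfloor.
\]
We write $[y_1,\dots,y_k]=1/(y_1-[y_2,\dots,y_k])$, the empty bracket being $0$. This continued fraction is defined whenever all $\Im y_i>0$.

\begin{defn}\label{def:resonant}
Let $0\le a\le j-2$ and $j+L\le n$. The pair $(a,j)$ is \emph{tuned} at $z$ if site $j$ is rich and calm, and
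\begin{equation}\label{eq:tuned}
\bigl|D_j-[D_{j-1},\dots,D_{a'}]-[D_{j+1},\dots,D_{j+L}]\bigr|\le\Lambda^{-2\ell}
\end{equation}
for $a'=a+1$ or for $a'=a+2$.

A \emph{pattern} is a list of pairs $(a_1,j_1),\dots,(a_m,j_m)$ in this range such that $j_{r+1}>j_r+L$, and such that for $r<s$ either $a_s\ge j_r$ or $a_s\le a_r$.

The segment is \emph{resonant} at $z$ if at least $m$ sites are not calm, or if it or its mirror image has a pattern all of whose pairs are tuned.
\end{defn}

The intervals of a pattern are nested or have disjoint interiors, like a system of parentheses. This keeps the number of patterns exponential in $n$.

\begin{prop}\label{prop:rare}
Let the side trees be independent random trees of finite depths at least $\ell+1$. If $n$ is large, then for each $z$ satisfying \eqref{eq:z} the segment is resonant with probability at most $e^{-Kn}$.
\end{prop}

\begin{proof}
A pattern is determined by the set of the $j_r$ and the multiset of the $a_r$. Indeed, $a_1$ is the largest member of the multiset below $j_1$, and we can remove it and repeat. So there are at most $2^n4^n$ patterns.

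Fix one. Reveal the side trees other than $\tau_{j_1},\dots,\tau_{j_m}$, and then reveal these in order. When we reach $\tau_{j_r}$, both continued fractions in \eqref{eq:tuned} are known. By Proposition \ref{prop:digits}, all the pairs are tuned with probability at most $(2q)^m$. Using Proposition \ref{prop:calm} as well, we bound the probability of resonance by
\[
2^nq^m+2\cdot8^n(2q)^m\le3\cdot16^n\,c^{-\delta\ell n/2880},
\]
where we used $m\ge\delta n/(360\ell)$. For large $\ell$ this is at most $e^{-Kn}$.
\end{proof}

\subsection{}
The next statement is deterministic. It says that an approximate eigenvector that stays visible along a segment forces a resonance.

\begin{prop}\label{prop:forces}
Let $n$ be large, depending on $\Lambda$. Let $0<h\le n^{-6}$ and $\eta=h^5$, and let $z=E+\mathrm i\eta$ satisfy \eqref{eq:z}. Consider a segment with $n$ sites, at least $\delta n$ of them rich. Let $u$ be real and satisfy the hypotheses of Lemma \ref{lem:side} at every site, and suppose that
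\[
\max(|\psi_i|,|\psi_{i+1}|)\ge h\qquad(1\le i<n).
\]
If $h\ge\Lambda^{-\gamma n}$, or if $\psi_0=\psi_{n+1}=0$, then the segment is resonant at $z$.
\end{prop}

\begin{proof}
We may assume that fewer than $m$ sites are not calm. Below, $o(1)$ denotes a quantity that tends to $0$ as $n\to\infty$, uniformly in everything except $\Lambda$.

\medskip\noindent\textbf{Slopes.}
At a calm site, \eqref{eq:side1} gives
\begin{equation}\label{eq:calmeq}
|D_i\psi_i-\psi_{i-1}-\psi_{i+1}|\le6\sqrt{\eta\Lambda}=o(1)\,h.
\end{equation}
Hence for a calm site $i<n$,
\begin{equation}\label{eq:propagate}
|\psi_{i+1}|\le|\psi_i|\quad\Longrightarrow\quad |\psi_i|\ge h\ \text{ and }\ |\psi_{i-1}|\ge\sqrt\Lambda\,|\psi_i|.
\end{equation}
The mirror image of this statement also holds.

Choose greedily $10m$ rich sites in $[L+2,n-L-1]$ at mutual distances greater than $2L$. The windows $[j-L,j+L]$ around them are disjoint, so at least $9m$ of the windows are entirely calm. We keep only the corresponding sites. Such a site $j$ is \emph{descending} if $|\psi_{j+L+1}|\le|\psi_{j+L}|$, and \emph{ascending} if $|\psi_{j-L-1}|\le|\psi_{j-L}|$.

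If $j<j'$, all sites between them are calm, and $j'$ is not ascending, then $j$ is descending by \eqref{eq:propagate}. So at most $m$ of our sites are of neither type. Passing to the mirror image if necessary, we have $4m$ descending sites.

\medskip\noindent\textbf{The pattern.}
Put $c_i=\psi_i\psi_{i+1}$. For descending $j$ put $\varepsilon_j=\psi_j^2\Lambda^{-3\ell}$. By \eqref{eq:propagate},
\begin{equation}\label{eq:drop}
|\psi_j|\ge h,\qquad |c_{j-1}|>\varepsilon_j,\qquad |c_{j+L}|\le\psi_j^2\Lambda^{-L}=\varepsilon_j\Lambda^{-L/2}.
\end{equation}
Call $j$ \emph{enclosed} if $|c_i|\le\varepsilon_j$ for some $0\le i<j$, and let $a(j)$ be the largest such $i$. Then $a(j)\le j-2$.

If $\psi_0=0$, every descending site is enclosed. Otherwise $h\ge\Lambda^{-\gamma n}$. If $j<j'$ are descending and $j'$ is not enclosed, then $\varepsilon_{j'}<|c_{j+L}|$, and so $\psi_{j'}^2<\psi_j^2\Lambda^{-L/2}$. Since $\Lambda^{-2\gamma n}\le\psi_j^2\le1$, at most $1+4\gamma n/L\le m+2$ descending sites are not enclosed. In either case we can choose $m$ enclosed sites.

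Let $j<j'$ be two of them, with $a(j')<j$. The maximality of $a(j')$ gives $\varepsilon_{j'}<|c_{j+L}|\le\varepsilon_j$. Thus $|c_{a(j')}|\le\varepsilon_j$, and $a(j')\le a(j)$. So the pairs $(a(j),j)$ form a pattern. We fix one of them, write $a=a(j)$, and show that it is tuned.

\medskip\noindent\textbf{The right side.}
Put $y_i=\psi_i/\psi_{i-1}$ and $r_i=[D_i,\dots,D_{j+L}]$. For $j<i\le j+L$ we have $|y_i|\le\Lambda^{-1/2}$ and $|r_i|\le2/\Lambda$. By \eqref{eq:calmeq}, $1/y_i=D_i-y_{i+1}+o(1)$. Therefore
\[
|y_i-r_i|\le\Lambda^{-1}|y_{i+1}-r_{i+1}|+o(1).
\]
Since $|y_{j+L+1}|\le1$ and $r_{j+L+1}=0$, we obtain
\begin{equation}\label{eq:right}
\bigl|\psi_{j+1}/\psi_j-[D_{j+1},\dots,D_{j+L}]\bigr|\le\Lambda^{-L}+o(1).
\end{equation}

\medskip\noindent\textbf{The left side.}
The sites between $a$ and $j$ need not be calm. However,
\[
|c_i|>\varepsilon_j\ge h^2\Lambda^{-3\ell}\qquad(a<i<j).
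\]
Let $v$ solve $v_{i+1}=D_iv_i-v_{i-1}$ with $v_a=\psi_a$ and $v_{a+1}=\psi_{a+1}$. Put $f_i=v_i/\psi_i$ for $a<i\le j$, and $W_i=v_{i+1}\psi_i-v_i\psi_{i+1}$. Then $f_{a+1}=1$ and $W_a=0$. For $a<i<j$,
\[
W_i-W_{i-1}=f_i\psi_i(D_i\psi_i-\psi_{i-1}-\psi_{i+1}),\qquad f_{i+1}-f_i=W_i/c_i.
\]
We have $8n^2\sqrt\eta/\varepsilon_j=o(1)$. So induction and \eqref{eq:side2} give $|W_i|\le8n\sqrt\eta$ and $|f_{i+1}-1|\le1/2$ for $a<i<j$. In particular $|v_j|\ge|\psi_j|/2$, and
\begin{equation}\label{eq:left1}
\Bigl|\frac{v_{j-1}}{v_j}-\frac{\psi_{j-1}}{\psi_j}\Bigr|=\frac{|W_{j-1}|}{|v_j\psi_j|}\le\frac{16n\sqrt\eta}{h^2}=o(1).
\end{equation}

Write $v=\psi_av'+\psi_{a+1}v''$, where $v'$ and $v''$ solve the same recurrence with initial values $(1,0)$ and $(0,1)$. Then
\[
v'_{j-1}/v'_j=[D_{j-1},\dots,D_{a+2}],\qquad v''_{j-1}/v''_j=[D_{j-1},\dots,D_{a+1}].
\]
One of $|\psi_av'_j|$ and $|\psi_{a+1}v''_j|$ is at least $|v_j|/2$. In the first case, constancy of the Wronskian gives
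\begin{equation}\label{eq:left2}
\Bigl|\frac{v_{j-1}}{v_j}-\frac{v'_{j-1}}{v'_j}\Bigr|=\frac{|\psi_{a+1}|}{|v_jv'_j|}\le\frac{2|c_a|}{|v_j|^2}\le8\Lambda^{-3\ell}.
\end{equation}
In the second case the same bound holds for $v''$.

Finally, $D_j=\psi_{j-1}/\psi_j+\psi_{j+1}/\psi_j+o(1)$ by \eqref{eq:calmeq}. By \eqref{eq:right}--\eqref{eq:left2}, for one of the two values of $a'$ the left side of \eqref{eq:tuned} is at most $8\Lambda^{-3\ell}+\Lambda^{-L}+o(1)$. This is less than $\Lambda^{-2\ell}$, as required.
\end{proof}

\section{Pure point spectrum}\label{s:pp}

\subsection{}
Put $E_0=2\Lambda_0$ and $I=\{E\in\RR:2\Lambda\le|E|\le4\Lambda\}$. The interiors of these countably many sets cover $\{|E|>E_0\}$, so we may work with a fixed $\Lambda$. We use the scales
\[
n_k=d^{2k},\qquad h_k=\Lambda^{-\gamma n_k},\qquad \theta_k=h_{k-1}^{1/2}.
\]
Since $d\ge4$ and $\Lambda_0$ is large,
\begin{equation}\label{eq:scales}
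h_{k+1}\le h_k^{16},\qquad \theta_k\ge h_k^{1/32},\qquad b^{n_{k+3}}\le h_k^{-1/100}.
\end{equation}
The first step shows that approximate eigenvectors can be cut off at little cost, at all energies simultaneously.

\begin{prop}\label{prop:cut}
Almost surely, the following holds for all large $k$. Let $E\in I$, and let $u$ be a real function on $B_{n_{k+2}}$ with
\[
\|u\|\le1,\qquad \|\one_{|x|>n_k}(A_{n_{k+2}}-E)u\|\le h_k^5.
\]
Then there is a subtree $S$ with $B_{n_k+1}\subset S\subset B_{n_{k+1}}$ and
\[
\|A(\one_Su)-\one_SAu\|\le h_k^{9/10}.
\]
\end{prop}

\begin{proof}
On a path $x_0,\dots,x_{n_{k+1}+1}$, consider the two segments $n_k<i\le dn_k$ and $dn_k<i\le n_{k+1}$, with side trees taken in $B_{n_{k+2}}$. Let $X_1$ and $X_2$ be the sets of $E\in I$ for which they are resonant at $E+\mathrm ih_k^5$. We claim that almost surely, for large $k$, the sets $X_1$ and $X_2$ are disjoint for every path.

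Suppose that the side trees of the first segment have $V$ vertices in all. Membership in $X_1$ is decided by at most $5V^2$ inequalities, namely \eqref{eq:tuned}, its mirror image, and $|g_y|\le1$. Each bounds the modulus of a ratio of characteristic polynomials of forests with at most $V$ vertices. So each is a polynomial inequality in $E$ of degree at most $2V$.

The roots of those polynomials that are not identically zero, together with the endpoints of $I$, divide $I$ into open intervals. Each interval lies in $X_1$ or is disjoint from it. Let $Y_1$ consist of the division points and the midpoints of the intervals, so that $|Y_1|\le30V^3$. Define $Y_2$ in the same way.

If $X_1$ meets $X_2$, then $Y_1$ meets $X_2$ or $Y_2$ meets $X_1$. This is clear if the common point is a division point. Otherwise it lies in intervals $J_1\subset X_1$ and $J_2\subset X_2$ of the two divisions. Then either $J_1$ contains an endpoint of $J_2$, or $J_1\subset J_2$.

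On the right side of \eqref{eq:spine} the two segments are independent. By Proposition \ref{prop:rare}, the expected number of paths with $X_1\cap X_2\ne\varnothing$, and with $V\le b^{n_{k+2}}$ for both segments, is at most
\[
60\,c^{n_{k+1}+1}\,b^{3n_{k+2}}\,e^{-Kn_k}.
\]
This is summable in $k$. In view of \eqref{eq:growth}, the claim follows.

Now let $E$ and $u$ be given. Call an edge \emph{low} if its endpoints lie in $B_{n_{k+1}}\smallsetminus B_{n_k}$ and $|u|<h_k$ at both. On each path one of the two segments is not resonant. By (R) and Proposition \ref{prop:forces} with $h=h_k$, that segment contains a low edge. Let $S$ be the component of $o$ after the low edges are deleted. Then $B_{n_k+1}\subset S\subset B_{n_{k+1}}$. At most $b^{n_{k+1}}$ edges leave $S$, and each contributes a vector of norm at most $2h_k$ to $A(\one_Su)-\one_SAu$. We conclude by \eqref{eq:scales}.
\end{proof}

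\begin{defn}
A real solution of $A\psi=E\psi$ with $E\in I$ and $\psi(o)=1$ is \emph{truncatable} if $\|\psi\one_{B_r}\|\le b^r$ for all large $r$, and if for all large $k$ there is a set $S_k$ such that $\psi^{(k)}=\psi\one_{S_k}$ satisfies
\begin{equation}\label{eq:trunc}
B_{n_k}\subset S_k\subset B_{n_{k+1}},\qquad \|(A-E)\psi^{(k)}\|\le h_k^{1/2}.
\end{equation}
\end{defn}

\begin{prop}\label{prop:exist}
Almost surely, $\mu_T$-almost every $E$ in the interior of $I$ has a truncatable solution.
\end{prop}

\begin{proof}
Let $w=\sum_xb^{-|x|}$ and fix $M>0$. Call a function $\phi$ \emph{tempered} if
\[
\sum_xb^{-|x|}\phi(x)^2\le M\phi(o)^2.
\]
If moreover $\phi(o)=1$, then $\|\phi\one_{B_r}\|\le b^r$ as soon as $b^r\ge M$. In a real orthonormal eigenbasis of $A_{n_j}$, the vectors that are not tempered have $\sum\phi(o)^2\le w/M$.

Let $\Sigma_j$ be the set of eigenvalues in $I$ of the tempered basis vectors. Let $\Sigma'_j$ be the closure of $\bigcup_{i\ge j}\Sigma_i$, and put $\Sigma=\bigcap_j\Sigma'_j$. The finitely supported vectors form a core for $A$, so the spectral measures of $A_{n_j}$ at $o$ converge weakly to $\mu_T$. The sets $I^\circ\smallsetminus\Sigma'_j$ are open and increase with $j$. Hence
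\[
\mu_T(I^\circ\smallsetminus\Sigma)\le w/M.
\]
As $M$ is arbitrary, it is enough to treat $E\in\Sigma$.

Let $\phi$ be a tempered eigenvector of $A_{n_j}$ with eigenvalue $\lambda\in I$ and $\phi(o)=1$. We claim that \eqref{eq:trunc} can be satisfied for $\phi$ and $\lambda$ whenever $k_0\le k\le j-2$, where $k_0$ depends only on $T$, $\Lambda$ and $M$. We use downward induction on $k$. Apply Proposition \ref{prop:cut} to $u=b^{-n_{k+2}}\phi$ if $k=j-2$, and to $u=b^{-n_{k+2}}\phi^{(k+1)}$ otherwise. Its hypothesis holds because $h_{k+1}^{1/2}\le h_k^8$. The resulting set $S_k$ satisfies
\[
\|(A-\lambda)(\phi\one_{S_k})\|\le h_k^8+b^{n_{k+2}}h_k^{9/10}\le h_k^{1/2},
\]
which proves the claim.

For $E\in\Sigma$, take such eigenvectors with $j\to\infty$ and $\lambda\to E$. Along a subsequence they converge pointwise and each $S_k$ is eventually constant. The limit is truncatable.
\end{proof}

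\subsection{}\label{ss:wegner}
Next we show that the energy of a truncatable solution with an infinite cluster stays away from the spectrum of distant parts of the tree. Put $\sigma_k=\lfloor\alpha n_{k-1}\rfloor$. Let $\sE_k$ be the set of real $E'$ with $\Lambda\le|E'|\le5\Lambda$ for which some path with $\sigma_k$ vertices, with side trees taken in $B_{n_k}$, is resonant at $E'+\mathrm ih_{k-1}^{1/4}$.

The set $\sE_k$ depends only on $B_{n_k}$. By \eqref{eq:spine}, Proposition \ref{prop:rare} and the choice of $K$, for large $k$ and every $E'$ we have
\begin{equation}\label{eq:wegner}
\PP(E'\in\sE_k)\le(ce^{-K})^{\sigma_k}\le b^{-9n_{k+3}}.
\end{equation}
Let $F_k$ be the forest $B_{n_{k+2}}\smallsetminus B_{n_k}$.

\begin{prop}\label{prop:decay}
Almost surely, every truncatable solution in which the cluster of $o$ is infinite satisfies
\begin{equation}\label{eq:gap}
[E-\theta_k,E+\theta_k]\subset\sE_k,\qquad \dist(E,\spec F_k)\ge\theta_k
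\end{equation}
for all large $k$. It also satisfies \eqref{eq:decay} with $\kappa=\gamma/(8d^4)$.
\end{prop}

\begin{proof}
Let $|E'-E|\le\theta_k$. Put $u=b^{-n_k}\psi^{(k-1)}$ and $h=h_{k-1}^{1/20}$. Then $u$ is supported on $B_{n_k}$, and
\[
\|u\|\le1,\qquad \|(A_{n_k}-E')u\|\le2\theta_k\le h^5.
\]
By Proposition \ref{prop:uc} there is a path with $\sigma_k$ vertices along which the amplitudes of $u$ are at least
\[
\Lambda^{-C_1\sigma_k}b^{-n_k}\ge h_{k-1}^{1/40+1/100}\ge h.
\]
We take the whole path as a segment, so that both outer values are $0$. By (R) and Proposition \ref{prop:forces} it is resonant. Thus $E'\in\sE_k$.

Given $B_{n_k+1}$, the components of $F_k$ are $Z_{n_k+1}$ independent random trees of depth less than $n_{k+2}$. By \eqref{eq:wegner}, the probability that $Z_{n_k+1}\le b^{n_k+1}$ and $\spec F_k$ meets $\sE_k$ is at most
\[
b^{n_k+1}\,b^{n_{k+2}}\,b^{-9n_{k+3}}.
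\]
So almost surely $\spec F_k\cap\sE_k=\varnothing$ for all large $k$, and \eqref{eq:gap} follows.

The difference $\psi^{(k+1)}-\psi^{(k)}$ is supported on $F_k$. By \eqref{eq:trunc} and \eqref{eq:gap}, its norm is at most $2h_k^{1/2}/\theta_k\le h_k^{1/3}$. Summing, we get $\|\psi\one_{|x|>n_{k+1}}\|\le h_k^{1/4}$. For $n_{k+1}\le r<n_{k+2}$ we have $h_k^{1/4}\le\Lambda^{-2\kappa r}\le|E|^{-\kappa r}$, which gives \eqref{eq:decay}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tree}]
Consider a truncatable solution. If the cluster of $o$ is finite, the restriction to that cluster is a finitely supported eigenvector. Otherwise the solution lies in $\ell^2$ by Proposition \ref{prop:decay}, and so it is an eigenvector of the self-adjoint operator $A$. There are only countably many eigenvalues. By Proposition \ref{prop:exist}, $\mu_T$ is therefore purely atomic on $\{|E|>E_0\}$, and each of its atoms there has an eigenvector satisfying \eqref{eq:decay}. By rerooting, the spectral measure at every vertex is purely atomic on $\{|E|>E_0\}$. So the spectrum there is pure point. It remains to describe the eigenspaces.

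\medskip\noindent\textbf{Eigenvalues in $\sA$.}
Fix $E\in I$. Suppose that a real unit eigenvector $\psi$ for $E$ has $\psi(o)\ne0$, and that the cluster of $o$ is infinite. Put $h=\Lambda^{-C_1n}$. For large $n$, Proposition \ref{prop:uc} applied to $\psi/2$ gives a path with $n$ vertices along which $\psi$ has amplitudes at least $2h$.

Approximate $\psi$ in the graph norm of $A$ by real, finitely supported unit vectors. By (R) and Proposition \ref{prop:forces}, for all large $R$ this path is resonant in $B_R$ at $E+\mathrm ih^5$. By \eqref{eq:spine}, Proposition \ref{prop:rare} and Fatou's lemma, the probability that such a path exists is at most $(ce^{-K})^n$. Hence almost surely there is no such $\psi$.

The set $\sA$ is countable. By rerooting, almost surely every real eigenvector with eigenvalue in $\sA\cap I$ has only finite clusters. It is the orthogonal sum of its restrictions to them.

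\medskip\noindent\textbf{Eigenvalues outside $\sA$.}
Suppose that a nonzero eigenvector for $E$ vanishes somewhere. Then it vanishes at a vertex $y$ that has a neighbor where it does not vanish. By the equation at $y$ there are two such neighbors, and one of them is a child $y'$.

Let $T'$ be the tree formed by $y'$ and its descendants. Restricting the eigenvector shows that $E$ is an atom of $\mu_{T'}$, and also an eigenvalue of another component of $T\smallsetminus\{y\}$. The other components have countably many eigenvalues and are independent of $T'$. A fixed number outside $\sA$ is almost surely not an atom of $\mu_{T'}$. So almost surely this situation occurs only for $E\in\sA$.

For $E\notin\sA$, every nonzero eigenvector thus vanishes nowhere. It follows that $E$ is simple and is an atom of $\mu_T$, so its eigenvector satisfies \eqref{eq:decay}. This proves (ii). The Gram--Schmidt process preserves finite support, so (i) follows as well.

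\medskip\noindent\textbf{Infinitely many of the second kind.}
If $T$ is infinite, then almost surely its degrees are unbounded. Any vertex $x$ gives $t_{|x|+i}(T)\ge(\deg x)^i$ for all $i$, so $\mu_T$ has unbounded support. Hence it has infinitely many atoms in $\{|E|>E_0\}$. Those in $\sA$ have a finitely supported eigenvector that does not vanish at $o$. By Proposition \ref{prop:uc}(i) they are finite in number. This proves (iii).
\end{proof}

\section{Connection with random graphs}\label{s:graphs}

\subsection{}
Local convergence alone does not transfer Theorem \ref{thm:tree} to the eigenvectors of $G=G(N,c/N)$, since distant states of nearly equal energy could mix. The estimate \eqref{eq:wegner} is strong enough to rule this out.

Fix a vertex $o$ of $G$, and let $k=k(N)$ be the largest integer with $b^{n_{k+2}}\le N^{1/4}$. Then $N<b^{4n_{k+3}}$. We can couple $G$ with $T$ so that, with probability $1-o(1)$, the graph induced on the ball of radius $n_{k+2}$ about $o$ is $B_{n_{k+2}}$. Indeed, by \eqref{eq:growth} it suffices to explore $N^{1/4}$ vertices. At each of them the binomial and Poisson laws differ by $O(N^{-3/4})$ in total variation, and an extra edge appears among them with probability $O(N^{-1/2})$.

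Let $H$ be the graph left when the ball of radius $n_k$ is removed from $G$. Given that ball, $H$ is an Erd\H os--R\'enyi graph on the remaining vertices. We sum \eqref{eq:wegner} over the possible orders of $H$ and over its eigenvalues. This shows that, for each fixed $\Lambda$,
\begin{equation}\label{eq:outside}
\spec H\cap\sE_k=\varnothing
\end{equation}
with probability at least $1-o(1)-N^2b^{-9n_{k+3}}=1-o(1)$.

\begin{proof}[Proof of Theorem \ref{thm:graph}]
Let $E\notin\sA$ be an atom of $\mu_T$ in the interior of $I$. Every finite tree occurs with positive probability, so $T$ is infinite. By Theorem \ref{thm:tree} and Proposition \ref{prop:exist}, the eigenvector $\psi$ with $\psi(o)=1$ vanishes nowhere and is truncatable. Hence \eqref{eq:gap} holds.

Suppose that $N$ is large, that the coupling succeeds, and that \eqref{eq:outside} holds. Let $\chi$ be a real unit eigenvector of $G$ whose eigenvalue satisfies $|\lambda-E|\le\theta_k/2$. We claim that
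\begin{equation}\label{eq:tail}
\|\chi\one_{|x|>n_{j+1}}\|\le h_j^{3/4}\qquad(j_0\le j\le k),
\end{equation}
where $j_0$ depends only on $T$, $E$ and $\Lambda$. Here $|x|$ is the distance from $o$ in $G$, which may be infinite.

First let $j=k$. By \eqref{eq:gap} and \eqref{eq:outside}, the resolvents of $H$ and of $F_k$ at $\lambda$ have norm at most $2/\theta_k$. Let $f$ be the restriction of $A(\chi\one_{B_{n_k}})$ to generation $n_k+1$. Then $\chi\one_H=(\lambda-A_H)^{-1}f$. Put
\[
v=(\lambda-A_{F_k})^{-1}f,\qquad u=\chi\one_{B_{n_k}}+v.
\]
Then $(A_{n_{k+2}}-\lambda)u$ vanishes on $F_k$, and $\|u\|\le h_k^{-1/20}$ by \eqref{eq:scales}. Proposition \ref{prop:cut}, applied to $h_k^{1/20}u$, gives $S\subset B_{n_{k+1}}$ with
\[
\|(\lambda-A_H)(v\one_S)-f\|\le h_k^{17/20}.
\]
Therefore $\|\chi\one_H-v\one_S\|\le2h_k^{17/20}/\theta_k\le h_k^{3/4}$, which gives \eqref{eq:tail} for $j=k$.

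Next suppose that \eqref{eq:tail} holds for $j+1$, and put $u=\chi\one_{B_{n_{j+2}}}$. Then
\[
\|(A_{n_{j+2}}-\lambda)u\|\le b^{n_{j+3}}h_{j+1}^{3/4}\le h_j^5.
\]
Take $S$ from Proposition \ref{prop:cut}. The vector $u-u\one_S$ is supported on $F_j$, and $\dist(\lambda,\spec F_j)\ge\theta_j/2$. So its norm is at most $2(h_j^5+h_j^{9/10})/\theta_j$. Adding $h_{j+1}^{3/4}$, we obtain \eqref{eq:tail} for $j$.

It follows that every eigenvalue of $G$ within $\theta_k/2$ of $E$ is $(r,\varepsilon)$-localized, for an $r$ that does not depend on $N$. These eigenvalues carry the whole mass of the atom. Indeed, $\psi^{(k)}$ may be regarded as a vector on $G$, and by \eqref{eq:trunc} it is an approximate eigenvector with error $h_k^{1/2}=o(\theta_k)$. So if $\mu_G$ is the spectral measure of $G$ at $o$, then
\[
\mu_G\bigl([E-\theta_k/2,E+\theta_k/2]\bigr)\ge\|\psi\|^{-2}-o(1)=\mu_T(\{E\})-o(1).
\]

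For any finite set of atoms these intervals are disjoint when $N$ is large. The atoms of $\mu_T$ in $\{|E|>E_0\}\smallsetminus\sA$ have expected total mass $m_c$. By symmetry among the vertices, $\EE X_N(r,\varepsilon)/N$ is the expected $\mu_G$-mass of the $(r,\varepsilon)$-localized eigenvalues with $|\lambda|>E_0$. Letting $N\to\infty$ and then $r\to\infty$ proves the theorem.
\end{proof}

\end{document}
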